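# Beyond the Third Moment: Universality for Maxima of Sums of Independent Random Vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For bounded data, the maximum of $p$ dependent normalized sums of $n$ terms admits a Gaussian approximation when $n\gg(\log p)^3$. The condition drops to $n\gg(\log p)^2$ if there is no skewness and the correlations stay away from $\pm1$. Both conditions are sharp. We treat the remaining range, down to $n\gg\log p$, by comparing two non-Gaussian sums directly. Suppose their summands have exponential tails, share the first $m$ moments, and have correlations bounded away from $\pm1$. Then the two maxima have asymptotically the same distribution whenever $n\gg(\log p)^{(m+1)/(m-1)}$. The exponent is optimal for every $m$, and for bounded data $\log n$ moments suffice whenever $n\gg\log p$. The underlying result is a Lyapunov-type inequality of arbitrary order, which holds for every covariance matrix with an absolute constant and is sharp in each of its factors. Under a sparse eigenvalue condition we also find the rate for bounded data, by showing that non-Gaussian sums satisfy Gaussian anti-concentration bounds of all orders. Applications are given to the Rademacher wild bootstrap and to permutation tests.

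## 1. Introduction

Consider independent centered random vectors $X_i=(X_{i,1},\dots,X_{i,p})^T$, $1\le i\le n$, with $p=p_n$, and write
$$
S_n=\frac1{\sqrt n}\sum_{i=1}^nX_i,\qquad T_n=\max_{1\le j\le p}S_{n,j}. \tag{1}
$$
Let $S_n'$ and $T_n'$ be built in the same way from a second array $X_i'$. We ask when $T_n$ and $T_n'$ have nearly the same distribution, with $\log p$ allowed to be almost as large as $n$.

The law of $T_n$ determines the critical values of simultaneous tests and confidence intervals. In practice it is replaced by the law of a maximum obtained by Gaussian simulation, resampling or permutation, so these procedures rest on comparisons of this kind.

Chernozhukov, Chetverikov and Kato (2013, 2017) justified the Gaussian comparison for $n\gg(\log p)^7$. Deng and Zhang (2020) proposed to bypass the Gaussian law and to match further moments instead. They obtained $n\gg(\log p)^5$ from three moments. From five moments and an assumed anti-concentration property they obtained $n\gg(\log p)^4$. However many moments agree, their bounds do not pass $\log p=n^{1/3}$.

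The Gaussian theory has since overtaken these results. Koike (2021) and Chernozhukov, Chetverikov, Kato and Koike (2022) reached the exponent 5. For well-conditioned covariance matrices, the exponent 3 emerged from the work of Fang and Koike (2021), Chernozhukov, Chetverikov and Koike (2023), and Aronow and Lopatto (2026). For arbitrary covariance, Gao and Zhang (2026) and Lopes and Masini (2026) improved the dependence on $n$, and Chernozhukov, Chetverikov, Kato and Koike (2026a) obtained the optimal exponent 3; see also arXiv:2612.19649. Most recently, Chernozhukov, Chetverikov, Kato and Koike (2026b) proved the sharp rate
$$
\sqrt{(\log p)/n}+(\log p)^2/n
$$
for bounded data with a correlation gap and vanishing third moments. The Edgeworth expansion of Koike (2026) refines the approximation inside the Gaussian range. We know of no comparison theorem for generally dependent coordinates that applies when $\log p\gg\sqrt n$.

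Independent coordinates suggest what to expect. There the problem reduces to Cramér's theorem on large deviations. In the zones of Linnik, $m$ moments determine the tail of a normalized sum up to the level $n^{(m-1)/(2m+2)}$ (Ibragimov and Linnik, 1971).

We prove that this picture survives dependence. If $X_i$ and $X_i'$ have exponential tails and the same first $m$ moments, then
$$
\sup_t\big|\mathbb P\{T_n\le t\}-\mathbb P\{T_n'\le t\}\big|\le C K^{m/(m+1)}\Big(\frac{(\log p)^{m+1}}{n^{m-1}}\Big)^{1/(2m+2)}. \tag{2}
$$
Here $K$, defined in (3) below, measures how many coordinates are nearly identical. It is bounded under a correlation gap and never exceeds $1+\log p$. For bounded $K$ and $m=2,3,4,5,\dots$, the sample size requirement is $n\gg(\log p)^a$ with $a=3,\,2,\,5/3,\,3/2,\dots$, and each exponent is optimal. Neither sum needs to be close to a Gaussian vector. Matching of higher moments has been used for Euclidean balls by Zhilova (2020), with polynomial dependence on the dimension.

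Two ideas lie behind the proofs. The first concerns the smooth maximum $\beta^{-1}\log\sum_je^{\beta x_j}$, used with the Lindeberg method as in Chatterjee (2006) and Deng and Zhang (2020). Its worst-case error $(\log p)/\beta$ forces $\beta\gg(\log p)^{3/2}$ and causes the barrier at $n^{1/3}$. We show that $\beta\gg K\sqrt{\log p}$ is enough, because the associated Gibbs weights then concentrate on one cluster of coordinates. For Gaussian vectors this follows from the overlap identity of spin glass theory (Talagrand, 2011). For other sums, convexity turns that identity into an inequality that needs no Gaussian approximation. Closely related boundary estimates appear in Chernozhukov, Chetverikov, Kato and Koike (2026a,b).

The second idea gives rates. We bound all derivatives of a smoothed distribution function of $S_n$ by the powers of $\sqrt{\log(np)}$ that occur in the Gaussian case. The proof combines a determinant identity for near ties among several coordinates with an expansion in cumulants. It works for $\log p\le n^{1-\eta}$ with any fixed $\eta>0$.

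Section 2 states the main results and their consequences for resampling. Section 3 gives the general comparison theorem, and Section 4 the anti-concentration theorems. Section 5 contains lower bounds. All proofs are in the Appendix.

We assume $p\ge3$. The matrix $\Sigma=\operatorname{Cov}(S_n)$ is scaled to have unit diagonal, which leaves the class of rectangles unchanged. For tensors, $\|\cdot\|_{\max}$ and $\|\cdot\|_1$ are the entrywise $\ell_\infty$ and $\ell_1$ norms, and $\langle\cdot,\cdot\rangle$ is the entrywise inner product. The tensor of $a$-th partial derivatives of $f$ is $\nabla^af$. We write $C_0$ for an absolute constant and $C_{\rm index}$ for a constant depending only on the index. Their values may change between occurrences.

## 2. Universality of the maxima

Let $\rho_n=\sup_A|\mathbb P\{S_n\in A\}-\mathbb P\{S_n'\in A\}|$, where $A$ runs over all products of $p$ intervals. This bounds the Kolmogorov–Smirnov distance for one-sided and two-sided maxima. The covariance enters only through the *crowding index*
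$$
K=\inf_{0<r\le1}\{r^{-2}+\log N(r)\},\qquad N(r)=\max_j\#\{k:|\Sigma_{jk}|>1-r^2/2\}. \tag{3}
$$
Three cases show its size; $\Sigma$ may be singular in each.

- If $|\Sigma_{jk}|\le1-c$ for all $j\ne k$, then $K\le\max\{1,1/(2c)\}$.
- If each coordinate has absolute correlation above $1/2$ with at most $n^a$ coordinates, itself included, then $K\le1+a\log n$. This allows duplicates and highly correlated blocks.
- In all cases $1\le K\le1+\log p$.

We say that the two arrays *match to order* $m\ge2$ if
$$
\mathbb EX_i^{\otimes a}=\mathbb E(X_i')^{\otimes a},\qquad 2\le a\le m,\quad 1\le i\le n. \tag{4}
$$

**2.1. A Lyapunov-type inequality.** Define
$$
g=1+\mathbb E\|S_n\|_\infty+\mathbb E\|S_n'\|_\infty,\qquad
\mathfrak M_q^q=\frac1n\sum_{i=1}^n\mathbb E\big(\|X_i\|_\infty^q+\|X_i'\|_\infty^q\big).
$$

**Theorem 1.** *If the arrays match to order $m$, then for $m<q\le m+1$,*
$$
\rho_n\le C_0\,g\,K^{1-1/q}\,\mathfrak M_q\,n^{-1/2+1/q}. \tag{5}
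$$

The dimension does not appear in (5), and the constant does not depend on $m$. Proposition 1 shows that (5) is attained, up to a factor depending on $m$, over the whole range of its parameters.

Without matching beyond the covariance, Chernozhukov, Chetverikov, Kato and Koike (2026a, Theorem 2) bound the Gaussian approximation error by essentially the same expression with $\log p$ in place of $K$. Thus matching $m$ moments replaces the total complexity $\log p$ by the local complexity $K$.

**Corollary 1.** *If also $\|X_i\|_\infty\le B$ and $\|X_i'\|_\infty\le B$ for all $i$, then*
$$
\rho_n\le C_0B^2K\,n^{1/(m+1)}\sqrt{(\log p)/n}.
$$
*In particular, $\rho_n\le C_0B^2K\sqrt{(\log p)/n}$ when $m\ge\log n$.*

For bounded $B$ and $K$, logarithmically many moments therefore determine the law of the maximum throughout the range $\log p=o(n)$.

**2.2. Exponential tails.** A condition on individual coordinates can replace the condition on $\|X_i\|_\infty$.

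**Theorem 2.** *Suppose that the arrays match to order $m$ and that*
$$
\mathbb E\exp(|X_{i,j}|/B)\le2,\qquad \mathbb E\exp(|X_{i,j}'|/B)\le2\qquad\text{for all }i,j. \tag{6}
$$
*Then $\rho_n$ is at most the right-hand side of (2), with $C=C_{m,B}$.*

Taking $X_i'$ Gaussian gives a high-dimensional version of Linnik's zones of normal convergence. If the cumulant tensors of orders $3,\dots,m$ of each $X_i$ vanish and $K$ is bounded, the Gaussian approximation holds for $\log p=o(n^{(m-1)/(m+1)})$. Proposition 2 shows that this range cannot be enlarged.

**2.3. Rates for bounded data.** For bounded data, the exponent $1/(2m+2)$ in (2) can be raised to $1/2$ if small sets of coordinates are nondegenerate:
$$
u^T\Sigma u\ge\kappa\|u\|_2^2\quad\text{for all $u$ with at most $R$ nonzero entries.} \tag{7}
$$
This condition permits $\Sigma$ to have rank much smaller than $p$. Let $L=\log(np)$.

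**Theorem 3.** *Fix $\delta\in(0,1/2)$ and let $a^*=\lceil2/\delta\rceil$. There is an $R$ depending only on $\delta$ with the following property. If $\|X_i\|_\infty\le B$, $\|X_i'\|_\infty\le B$, the arrays match to order 2, and (7) holds with $\kappa>0$, then*
$$
\rho_n\le C_{\delta,B,\kappa}\bigg\{\sum_{a=3}^{a^*}\Big(\frac Ln\Big)^{a/2}\sum_{i=1}^n\big\|\mathbb EX_i^{\otimes a}-\mathbb E(X_i')^{\otimes a}\big\|_{\max}+n^\delta\sqrt{\frac Ln}\bigg\}. \tag{8}
$$
*In particular, if the arrays match to order $m$, then*
$$
\rho_n\le C_{\delta,B,\kappa}\Big\{\frac{L^{(m+1)/2}}{n^{(m-1)/2}}+n^\delta\sqrt{\frac Ln}\Big\}. \tag{9}
$$

By Proposition 2, both terms in (9) are needed when $p\ge n$, apart from the factor $n^\delta$. For $m=3$ and Gaussian $S_n'$, Chernozhukov, Chetverikov, Kato and Koike (2026b) obtain this rate without $n^\delta$ and under a pairwise gap alone.

**2.4. Wild bootstrap and permutation tests.** Let $\mathbb P^*$ denote probability given the data. For a resampled maximum $T_n^*$, put $t_\alpha^*=\inf\{t:\mathbb P^*\{T_n^*>t\}\le\alpha\}$.

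**Theorem 4.** *Fix $m\ge2$, $B$ and $\alpha\in(0,1)$. Suppose that the $X_i$ satisfy (6) and that $K^{2m}(\log p)^{m+1}=o(n^{m-1})$. Then $\mathbb P\{T_n>t_\alpha^*\}\to\alpha$ in each of the following cases.*

*(i) (Rademacher wild bootstrap.) $\mathbb EX_i^{\otimes a}=0$ for all $i$ and all odd $a\le m$. The statistic $T_n$ is as in (1), and $T_n^*=\max_jn^{-1/2}\sum_iW_iX_{i,j}$ with independent fair signs $W_i$.*

*(ii) (Permutation test.) The first $n_1$ observations come from one population and the other $n_2=n-n_1$ from a second. The populations have the same moments up to order $m$, and $n_1/n$ stays away from 0 and 1. Here $T_n$ is the largest coordinate of $\sqrt{n_1n_2/n}$ times the difference of the sample means, and $T_n^*$ is computed after a uniform random permutation of the observations.*

Both procedures are exact under full symmetry or exchangeability; see Arlot, Blanchard and Roquain (2010) for the first. Theorem 4 says how much of that invariance is needed in a given dimension.

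When the third and fifth moments vanish we may take $m=6$. For bounded $K$, part (i) then requires $n\gg(\log p)^{7/5}$, and Proposition 2 shows that this exponent is optimal. Theorem 3 of Deng and Zhang (2020) requires $n\gg(\log p)^4$ and an anti-concentration assumption under these moment conditions. Their theorem concerns data centered at the sample mean and also covers the Kolmogorov–Smirnov distance. Ours concerns the level of the test centered at the null value. In part (ii) the populations may be skewed, so the Gaussian approximation may fail.

**Remark 1.** Some questions remain open. We do not know whether (9) holds when $K$ is merely bounded. For bounded i.i.d. data with $K$ growing like a power of $n$, we do not claim that Corollary 1 gives the exact range of universality. Also, (4) matches the summands individually, whereas Deng and Zhang (2020) can match averages when $m\le3$.

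## 3. Comparison theorems

Rectangles and resampling tests are both instances of a competition between two maxima.

**3.1. Two competing maxima.** Let $\mathcal F$ be a finite set, split into nonempty parts $\mathcal F_0$ and $\mathcal F_1$. Let $S=\sum_{i=1}^n\xi_i$ be a sum of independent centered vectors in $\mathbb R^{\mathcal F}$. Put $d(j,k)=\|S_j-S_k\|_{L_2}$ and assume
$$
d(j,k)\ge1\qquad\text{for }j\in\mathcal F_0,\ k\in\mathcal F_1. \tag{10}
$$
In this setting $K$ is defined as in (3), with $N(r)=\max_j\#\{k:d(j,k)<r\}$. Given offsets $c_k\in\mathbb R$, let $M_s(x)=\max_{k\in\mathcal F_s}(x_k-c_k)$ for $s=0,1$. Call a Borel set $A$ *admissible* if
$$
\{M_0>M_1\}\subseteq A\subseteq\{M_0\ge M_1\}.
$$

To recover a rectangle in $\mathbb R^p$, let $\mathcal F_1$ index its finite faces $\{v_k\cdot x=c_k\}$, with outer normals $v_k\in\{\pm e_1,\dots,\pm e_p\}$. Let $\mathcal F_0=\{0\}$, $v_0=0$ and $c_0=0$, and map $x\in\mathbb R^p$ to $(v_k\cdot x)_{k\in\mathcal F}$. The rectangle is then the preimage of an admissible set, and (10) holds for the image of $S_n$. The map increases neither the supremum norm nor the crowding index.

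**Theorem 5.** *Let $S'=\sum_{i=1}^n\xi_i'$ be a second such sum, with $\mathbb E\xi_i^{\otimes a}=\mathbb E(\xi_i')^{\otimes a}$ for all $i$ and all $a\le m$, where $m\ge2$. Assume (10), let $A$ and $A'$ be admissible for the same offsets, and put $g=1+\mathbb E\|S\|_\infty+\mathbb E\|S'\|_\infty$.*

*(i) For $m<q\le m+1$ and $\Lambda^q=\sum_i\mathbb E(\|\xi_i\|_\infty^q+\|\xi_i'\|_\infty^q)$,*
$$
|\mathbb P\{S\in A\}-\mathbb P\{S'\in A'\}|\le C_0\,gK^{1-1/q}\Lambda.
$$

*(ii) If every coordinate $\zeta$ of every $\xi_i$ and $\xi_i'$ satisfies*
$$
\mathbb E\exp(|\zeta|/b)\le2, \tag{11}
$$
*then the same difference is at most $C_m\,gK^{1-1/q}n^{1/q}b$, with $q=m+1$.*

**3.2. The smooth maximum.** For a scale $\tau>0$, let $\beta=1/(4\tau)$ and
$$
\pi_k(x)=\frac{e^{\beta(x_k-c_k)}}{\sum_{j\in\mathcal F}e^{\beta(x_j-c_j)}},\qquad h(x)=\sum_{k\in\mathcal F_0}\pi_k(x),\qquad \omega=h(1-h).
$$
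The function $h$ is a smooth version of the indicator of an admissible set. Its derivatives carry the factor $\omega$, which is small away from the boundary.

**Lemma 1.** *(i) For $a\ge1$ and all $x,u,t$,*
$$
|\partial_t^ah(x+tu)|\le a!\,(\|u\|_\infty/\tau)^a\,\omega(x+tu).
$$
*(ii) If the coordinates of a random vector $\xi$ satisfy (11) with $b\le\tau/2$, then for $a\ge1$ and $0\le t\le1$,*
$$
\mathbb E|\partial_t^ah(x+t\xi)|\le C_a(b/\tau)^a\,\omega(x).
$$

## 4. Anti-concentration of the maxima

Keep the setting of Section 3, and define
$$
\mathcal D=\tau\,\mathbb E\|S\|_\infty+\mathcal L,\qquad \mathcal L=\sum_{i=1}^n\mathbb E\|\xi_i\|_\infty^2I\{\|\xi_i\|_\infty>\tau\}. \tag{12}
$$
If (11) holds with $b\le\tau/2$, we may instead take $\mathcal L=nb^2e^{-2\tau/b}$. The next two results hold with either choice.

The first says that two independent draws from the weights $\pi(S)$ are close to each other. It does not require (10).

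**Lemma 2.** *For all offsets,*
$$
\mathbb E\sum_{j,k\in\mathcal F}\pi_j(S)\pi_k(S)\,d(j,k)^2\le C_0\mathcal D.
$$

**Theorem 6.** *Assume (10). For all offsets, all admissible $A$ and all $\epsilon\ge0$,*
$$
|\mathbb P\{S\in A\}-\mathbb Eh(S)|\le C_0K\mathcal D, \tag{13}
$$
$$
\mathbb P\{|M_0(S)-M_1(S)|\le\epsilon\}\le C_0(K+\epsilon/\tau)\mathcal D. \tag{14}
$$

For $\|X_i\|_\infty\le B$ and $\tau=B/\sqrt n$, inequality (14) gives
$$
\sup_t\mathbb P\{|T_n-t|\le\epsilon\}\le C_0(\epsilon+KB/\sqrt n)\,\mathbb E\|S_n\|_\infty.
$$
This has the form of the Gaussian inequalities of Nazarov (2003) and Chernozhukov, Chetverikov and Kato (2015). It remains informative far outside the range of Gaussian approximation.

The next theorem is the higher-order counterpart. For a rectangle in $\mathbb R^p$, we regard $h$ as a function on $\mathbb R^p$ through the map $x\mapsto(v_k\cdot x)$.

**Theorem 7.** *Fix $\delta\in(0,1/2)$ and an integer $a^*\ge1$. There is an $R$ depending only on $(\delta,a^*)$ with the following property. Let $S$ be a sum of at most $n$ independent centered vectors in $\mathbb R^p$ with $\|\xi_i\|_\infty\le B/\sqrt n$, whose covariance matrix satisfies (7). If $\beta=n^{1/2-\delta}\ge\sqrt L$, then for every rectangle,*
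$$
\|\mathbb E\nabla^ah(S)\|_1\le C_{\delta,a^*,B,\kappa}\,L^{a/2},\qquad1\le a\le a^*.
$$

The pointwise bound is of order $\beta^a$, so taking expectations removes the dependence on the smoothing scale. For Gaussian vectors, bounds of this type go back to Bentkus (1990) and Anderson, Hall and Titterington (1998). Fang, Koike, Liu and Zhao (2023) proved them for singular Gaussian laws and $a\le3$.

## 5. Lower bounds

The first construction uses a cluster of nearly identical coordinates, a mechanism also used by Chernozhukov, Chetverikov, Kato and Koike (2026a).

**Proposition 1.** *Fix $2\le m<q\le m+1$. Let $\ell\ge1$ and $p_1\ge3$ be integers, and let $\lambda>0$ satisfy $\ell\lambda\sqrt{\log p_1}\le1/C_m$ for a sufficiently large $C_m$. There are arrays matching to order $m$ with*
$$
g\le C_0\sqrt{\log p_1},\qquad K\le2\ell,\qquad\mathfrak M_qn^{-1/2+1/q}\le2\ell^{1/q}\lambda,
$$
*for which $\rho_n\ge\ell\lambda\sqrt{\log p_1}/C_m$.*

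For these arrays the two sides of (5) have the same order. The next result has $\Sigma=I_p$ and $K=1$.

**Proposition 2.** *Let all entries $X_{i,j}$ be i.i.d. with law $\mu$, and all $X_{i,j}'$ i.i.d. with a continuous law $\mu'$. Suppose both laws are fixed, bounded and standardized, and have the same first $m$ moments. Let $p\to\infty$ with $\log p=o(n)$, and put $\Delta_n=(\log p)^{(m+1)/2}n^{-(m-1)/2}$. For some $C$ and all large $n$:*

*(i) If the moments of order $m+1$ differ, then $\rho_n\ge\min(1,\Delta_n)/C-C\sqrt{(\log p)/n}$.*

*(ii) If $\mu$ is a lattice law, then $\rho_n\ge\sqrt{(\log p)/n}/C$.*

*Moreover:*

*(iii) Let $m$ be even. Let $\mu$ be continuous, with vanishing odd moments of order below $m$ and a positive moment of order $m+1$. If $\log p\ge n^{(m-1)/(m+1)+\epsilon}$ for some $\epsilon>0$, then the test in Theorem 4(i) has $\mathbb P\{T_n>t_\alpha^*\}\to1$.*

Such pairs exist for every $m$. For (i), perturb a uniform density by a Legendre polynomial of degree $m+1$. For (ii), take a lattice law with $m+1$ atoms, spread each atom slightly, and readjust the weights.

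## Appendix

### A1. Proofs of the results in Section 2

**A1.1. Proof of Theorems 1 and 2 and Corollary 1.** Apply Theorem 5 to the images of $X_i/\sqrt n$ and $X_i'/\sqrt n$ under the map of Section 3.1. Part (i) gives Theorem 1.

For bounded data, Hoeffding's inequality gives $g\le C_0B\sqrt{\log p}$. Corollary 1 follows with $q=m+1$.

Theorem 2 is trivial if $\log p>n$. Otherwise Bernstein's inequality gives the same bound on $g$, and we use part (ii) with $b=B/\sqrt n$. ∎

**A1.2. Proof of Theorem 3.** Constants here depend on $(\delta,B,\kappa)$. Let $\beta=n^{1/2-\delta}$. We may assume that $n$ is large and $\beta\ge\sqrt L$, since otherwise the bounds are trivial.

Then $\tau=1/(4\beta)\ge B/\sqrt n$, so $\mathcal L=0$ in (12). Also $K\le C$, because (7) with $R\ge2$ gives $|\Sigma_{jk}|\le1-\kappa$ for $j\ne k$. By (13), replacing the indicator of a rectangle by $h$ costs at most $Cn^\delta\sqrt{L/n}$ for each sum.

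Take the two arrays independent of each other, and let $U_i=n^{-1/2}(\sum_{k<i}X_k+\sum_{k>i}X_k')$. Telescoping and Taylor expansion give
$$
\mathbb Eh(S_n)-\mathbb Eh(S_n')=\sum_{i=1}^n\sum_{a=3}^{a^*}\frac{\big\langle\mathbb E\nabla^ah(U_i),\ \mathbb EX_i^{\otimes a}-\mathbb E(X_i')^{\otimes a}\big\rangle}{a!\,n^{a/2}}+\mathrm{Rem}.
$$
By Lemma 1(i), $|\mathrm{Rem}|\le Cn^{1-\delta(a^*+1)}\le C/n$.

The covariance matrix of $U_i$ differs from $\Sigma$ by at most $B^2/n$ in each entry, so it satisfies (7) with $\kappa/2$. Theorem 7 now gives (8). Since $L\le n$, (9) follows. ∎

**A1.3. Proof of Theorem 4.** Let $\hat\alpha=\mathbb P^*\{T_n^*\ge T_n\}$. Given the data, $T_n^*$ takes finitely many values, so $T_n>t_\alpha^*$ if and only if $\hat\alpha\le\alpha$. It suffices to show that $\hat\alpha$ converges in law to the uniform distribution. By the method of moments, we need for each fixed $k\ge1$ that
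$$
\mathbb E(1-\hat\alpha)^k=\mathbb P\Big\{T_n>\max_{1\le l\le k}T_{n,l}^*\Big\}\to\frac1{k+1}, \tag{15}
$$
where the $T_{n,l}^*$ are conditionally independent replicates.

Take $\mathcal F=\{0,\dots,k\}\times\{1,\dots,p\}$, let $\mathcal F_0$ be block 0, and set the offsets to zero. In each case we construct an $S'$ with exchangeable blocks. For such an $S'$,
$$
\mathbb P\{M_0(S')>M_1(S')\}\le\frac1{k+1}\le\mathbb P\{M_0(S')\ge M_1(S')\}.
$$
Theorem 5(ii) applies to both of these events and gives (15). Its bound tends to zero by the assumption on $K$ and $p$, since $g\le C\sqrt{\log p}$.

(i) Let $\xi_i=n^{-1/2}(X_i,W_{i,1}X_i,\dots,W_{i,k}X_i)$ and $\xi_i'=W_{i,0}\xi_i$, where all $W_{i,l}$ are independent fair signs. The even moments of $\xi_i$ and $\xi_i'$ agree, and the odd moments of order at most $m$ vanish for both. Different blocks are uncorrelated. Hence (10) holds and the crowding index is at most $K$. The blocks of $S'$ are exchangeable.

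(ii) Write $T_n=\max_j\sum_iw_iX_{i,j}$, where $\sum_iw_i=0$, $\sum_iw_i^2=1$ and $|w_i|\le C/\sqrt n$. Let $w^0=w$, and let $w^1,\dots,w^k$ be independent random permutations of $w$. For $l\ne l'$ we have $\mathbb E(w^l\cdot w^{l'})^2=1/(n-1)$. So, with probability tending to one, all these inner products are at most $1/2$ in absolute value.

Condition on weights with this property and put $\xi_i=(w_i^0X_i,\dots,w_i^kX_i)$. Then (10) holds and the crowding index is at most $K$. Define $\xi_i'$ in the same way, with all observations drawn from the first population. Theorem 5(ii) applies conditionally on the weights. After averaging over the weights, the blocks of $S'$ are exchangeable. ∎

### A2. Proofs of the results in Section 3

For $s=0,1$, write $\langle\cdot\rangle_{s,x}$ for the average over $k\in\mathcal F_s$ with weights proportional to $\pi_k(x)$. Put
$$
V_s(x)=\beta^{-1}\log\sum_{k\in\mathcal F_s}e^{\beta(x_k-c_k)}.
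$$
Then $h=\sigma(\beta(V_0-V_1))$ and $\omega=\sigma'(\beta(V_0-V_1))$, where $\sigma(y)=1/(1+e^{-y})$.

**A2.1. Proof of Lemma 1.** (i) We may take $t=0$. For complex $z$ let $A_s=\langle e^{z\beta u_k}\rangle_{s,x}$. Then
$$
h(x+zu)-h(x)=\omega(x)\,\frac{A_0-A_1}{h(x)A_0+(1-h(x))A_1}.
$$
If $|z|\le\tau/\|u\|_\infty$, then $|A_s-1|\le e^{1/4}-1<1/3$, so the fraction has modulus at most one. Cauchy's estimate gives the claim.

(ii) For $1\le r\le a$, the $r$-th derivative of $t\mapsto\beta V_s(x+t\xi)$ is $\beta^r$ times a cumulant of $\xi_k$ under $\langle\cdot\rangle_{s,x+t\xi}$. It is therefore at most $C_a\beta^r\langle|\xi_k|^a\rangle_{s,x+t\xi}^{r/a}$ in absolute value. Also $|\sigma^{(r)}|\le C_r\sigma'$. The chain rule gives
$$
|\partial_t^ah(x+t\xi)|\le C_a\beta^a\,\omega(x+t\xi)\sum_{s=0,1}\langle|\xi_k|^a\rangle_{s,x+t\xi}.
$$
Let $Z_s=\langle e^{\beta|\xi_k|}\rangle_{s,x}$. By Cauchy–Schwarz, $Z_s^{-1}\le\langle e^{\beta t\xi_k}\rangle_{s,x}\le Z_s$. Since $\log\sigma'$ is 1-Lipschitz, we get
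$$
\omega(x+t\xi)\le Z_0Z_1\,\omega(x),\qquad\langle|\xi_k|^a\rangle_{s,x+t\xi}\le Z_s\langle|\xi_k|^ae^{\beta|\xi_k|}\rangle_{s,x}.
$$
The resulting bound is $C_a\beta^a\omega(x)$ times an average, with nonrandom weights, of terms $|\xi_{k_4}|^a\exp(\beta\sum_{l=1}^4|\xi_{k_l}|)$. Since $8\beta b\le1$, Hölder's inequality and (11) bound the mean of each term by $C_ab^a$. ∎

**A2.2. Proof of Theorem 5.** The proof uses Lemma 2 and Theorem 6, which are proved in A3 without reference to Theorem 5.

*Step 1: choice of scale.* In case (i), let $\tau=\Lambda K^{-1/q}$. Then
$$
\sum_i\mathbb E\big\{(\|\xi_i\|_\infty/\tau)^q+(\|\xi_i'\|_\infty/\tau)^q\big\}=K. \tag{16}
$$
Hence $\mathcal L\le K\tau^2$ for $S$, for $S'$, and for any sum formed from their summands.

In case (ii), condition (10) forces $8nb^2\ge1$, so the claim is trivial if $K>n$. Otherwise let $\tau=2b(n/K)^{1/q}\ge2b$. Then
$$
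n(b/\tau)^q\le K, \tag{17}
$$
and $\mathcal L=nb^2e^{-2\tau/b}\le C_m\tau^2n(b/\tau)^q\le C_mK\tau^2$.

In both cases we must prove a bound $CgK\tau$, where $C$ is absolute in case (i) and depends on $m$ in case (ii). We may thus assume $K\tau\le1/16$. Then $\mathcal D\le C\tau g$, and (13) reduces the problem to bounding $|\mathbb Eh(S)-\mathbb Eh(S')|$.

*Step 2: the intermediate sums.* Take the arrays independent of each other and put $U_i=\sum_{k<i}\xi_k+\sum_{k>i}\xi_k'$. By Jensen's inequality, $\mathbb E\|U_i\|_\infty\le g$.

Second moments match, so the squared metric of $U_i$ is $d(j,k)^2-\mathbb E(\xi_{i,j}-\xi_{i,k})^2$. The subtracted term is at most $4(\tau^2+K\tau^2)$ in case (i) and $8b^2$ in case (ii). In both cases it is at most $1/2$. The squared distances between $\mathcal F_0$ and $\mathcal F_1$ therefore remain at least $1/2$.

Now $\omega=\sum_{j\in\mathcal F_0,k\in\mathcal F_1}\pi_j\pi_k$, and a translation only changes the offsets. Lemma 2 applied to $U_i$ yields
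$$
\sup_x\mathbb E\,\omega(U_i+x)\le C\tau g. \tag{18}
$$

*Step 3: replacement.* Write
$$
\mathbb Eh(S)-\mathbb Eh(S')=\sum_i\{\mathbb Eh(U_i+\xi_i)-\mathbb Eh(U_i+\xi_i')\}
$$
and expand at $U_i$. The terms of order at most $m$ cancel. Let $R_i(u)$ be the Taylor remainder of $h(U_i+u)$ after order $m$.

In case (i), Lemma 1(i) and (18) give $\mathbb E|R_i(u)|\le C\tau g(\|u\|_\infty/\tau)^{m+1}$ for fixed $u$. Since $R_i(u)$ is the remainder after order $m-1$ minus the term of order $m$, the same bound holds with exponent $m$. Hence it holds with exponent $q$. We integrate over $u=\xi_i$ and $u=\xi_i'$, which are independent of $U_i$. By (16) the total is at most $CK\tau g$.

In case (ii), Lemma 1(ii) and (18) give $\mathbb E|R_i(\xi_i)|+\mathbb E|R_i(\xi_i')|\le C(b/\tau)^q\tau g$. By (17) the total is again at most $CK\tau g$. ∎

### A3. Proofs of the results in Section 4

**A3.1. Proof of Lemma 2.** Write $\pi=\pi(S)$ and $\pi^i=\pi(S-\xi_i)$. The vector $\xi_i$ is centered and independent of $\pi^i$. Differentiating $\xi_i\cdot\pi(\cdot)$ along the segment from $S-\xi_i$ to $S$ gives
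$$
\mathbb E\,\xi_i\cdot\pi=\frac\beta2\int_0^1\mathbb E\sum_{j,k}(\pi_j\pi_k)(S-\xi_i+s\xi_i)\,(\xi_{i,j}-\xi_{i,k})^2\,ds. \tag{19}
$$
The integrand is nonnegative, so a lower bound follows by restricting it to any event.

We construct nonrandom numbers $\gamma_i(j,k)\ge0$ such that
$$
\begin{aligned}
&\text{(a)}\quad d(j,k)^2\le\sum_i\gamma_i(j,k)+C_0\mathcal L,\\
&\text{(b)}\quad \beta\,\mathbb E\sum_{j,k}\pi_j^i\pi_k^i\gamma_i(j,k)\le C_0\,\mathbb E\,\xi_i\cdot\pi,\\
&\text{(c)}\quad \sum_i\mathbb E\sum_{j,k}\pi_j\pi_k\gamma_i(j,k)\le C_0\sum_i\mathbb E\sum_{j,k}\pi_j^i\pi_k^i\gamma_i(j,k)+C_0\mathcal L.
\end{aligned}
$$
These imply the lemma, because $\sum_i\xi_i\cdot\pi=S\cdot\pi\le\|S\|_\infty$.

*First choice of $\mathcal L$.* Let
$$
\gamma_i(j,k)=\mathbb E(\xi_{i,j}-\xi_{i,k})^2I\{\|\xi_i\|_\infty\le\tau\}\le4\tau^2.
$$
Then (a) is immediate. On $\{\|\xi_i\|_\infty\le\tau\}$, the product $\pi_j\pi_k$ stays within a factor $e$ of $\pi_j^i\pi_k^i$ along the segment. With (19) this gives (b). It also gives (c), since the complementary events contribute at most $4\tau^2\sum_i\mathbb P\{\|\xi_i\|_\infty>\tau\}\le4\mathcal L$.

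*Second choice of $\mathcal L$.* Here $\beta b\le1/8$. Let $Z=\sum_l\pi_l^ie^{\beta|\xi_{i,l}|}$. As in A2.1, along the segment
$$
e^{-\beta|\xi_{i,j}|}Z^{-1}\le\pi_j(S-\xi_i+s\xi_i)/\pi_j^i\le e^{\beta|\xi_{i,j}|}Z. \tag{20}
$$
Condition on $\pi^i$. Jensen's inequality and (11) give $\mathbb EZ^{1/(\beta b)}\le2$. So the event
$$
\{\beta|\xi_{i,j}|\le1,\ \beta|\xi_{i,k}|\le1,\ Z\le e\}
$$
fails with probability at most $6e^{-4\tau/b}$. By Cauchy–Schwarz, the mean of $(\xi_{i,j}-\xi_{i,k})^2$ over this event is at least
$$
\gamma_i(j,k)=\big\{\mathbb E(\xi_{i,j}-\xi_{i,k})^2-C_0b^2e^{-2\tau/b}\big\}_+.
$$
Then (a) holds, and (b) follows from (19) and the lower bound in (20). The upper bound in (20) and Hölder's inequality give $\mathbb E(\pi_j\pi_k\mid\pi^i)\le2\pi_j^i\pi_k^i$, which proves (c). ∎

**A3.2. Proof of Theorem 6.** By (10) and Lemma 2, $\mathbb E\,\omega(S)\le C_0\mathcal D$ for all offsets.

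Let $D=V_0(S)-V_1(S)$. Adding a constant to the offsets in $\mathcal F_0$ shifts $D$ by an arbitrary amount, and $\sigma'\ge1/6$ on $[-1,1]$. Hence
$$
\sup_t\mathbb P\{|D-t|\le1/\beta\}\le C_0\mathcal D. \tag{21}
$$
Also $|h(S)-I\{D\ge0\}|\le2\omega(S)$. It remains to compare $\{D\ge0\}$ with $\{S\in A\}$.

We omit the argument $S$ and put $M=\max(M_0,M_1)$. If $S\in A$ and $D<0$, then $V_1>V_0\ge M_0=M$. If $S\notin A$ and $D\ge0$, then $V_0\ge V_1\ge M_1=M$. In both cases $\min(V_0,V_1)\ge M$. On the other hand,
$$
\max(V_0,V_1)\le\beta^{-1}\log\sum_{k\in\mathcal F}e^{\beta(S_k-c_k)}=M+\beta^{-1}\log\big(1/\max_k\pi_k\big).
$$
So whenever the two events disagree,
$$
\beta|D|\le\log\big(1/\max_k\pi_k\big). \tag{22}
$$

Fix $r\in(0,1]$. By Lemma 2 and Markov's inequality, outside an event of probability $C_0\mathcal D/r^2$ we have
$$
\tfrac12\le\sum_{j,k}\pi_j\pi_kI\{d(j,k)<r\}\le N(r)\max_k\pi_k.
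$$
There (22) gives $\beta|D|\le\log(2N(r))$. By (21), this has probability at most $C_0(1+\log N(r))\mathcal D$. Taking the infimum over $r$ proves (13).

The probability in (14) is $\mathbb P\{M_0-M_1\ge-\epsilon\}-\mathbb P\{M_0-M_1>\epsilon\}$. By (13) with shifted offsets, it is at most
$$
\mathbb E\sigma(\beta(D+\epsilon))-\mathbb E\sigma(\beta(D-\epsilon))+C_0K\mathcal D\le C_0(\beta\epsilon+K)\mathcal D.\qquad∎
$$

**A3.3. Proof of Theorem 7.** Put $t^*=a^*+\lceil a^*/(2\delta)\rceil$ and $R=t^*+1$. Constants $C$ depend only on $(\delta,a^*,B,\kappa)$. Here $\Sigma=\operatorname{Cov}(S)$, so $\|\Sigma\|_{\max}\le B^2$. All functions are regarded as functions of $x\in\mathbb R^p$.

Let $\mathcal J_l$ be the family of sets $J\subseteq\mathcal F$ with $l+1$ elements for which the vectors $v_k$, $k\in J$, are affinely independent. For $J\in\mathcal J_l$ define
$$
f_J=\beta^l\prod_{k\in J}\pi_k.
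$$
This is a smoothed density for the event that the faces in $J$ tie for the maximum. Note that $h=f_{\{0\}}$.

We have $\nabla\pi_k=\beta\pi_k(v_k-\bar v)$, where $\bar v=\sum_j\pi_jv_j$. For bounded $l$ and $a$ it follows that
$$
\sum_{J\in\mathcal J_l}f_J\le\beta^l,\qquad\|\nabla^af_J(x+u)\|_1\le C\beta^af_J(x)\quad\text{if }\|u\|_\infty\le2B/\sqrt n. \tag{23}
$$
With $Q$ ranging over the monomials of degree $\nu$ in $p$ variables, define
$$
H(l,a,\nu)=\sum_{J\in\mathcal J_l}\max_Q\big\|\mathbb E\,Q(S)\nabla^af_J(S)\big\|_1,\qquad
\theta_t=\max_{l+a+\nu\le t}\frac{H(l,a,\nu)}{L^{(l+a+\nu)/2}}.
$$
Set $H(l,a,-1)=0$. It suffices to prove $\theta_{a^*}\le C$.

By Hoeffding's inequality, $\mathbb P\{\|S\|_\infty>y\}\le2pe^{-y^2/(2B^2)}$. Together with (23) and $\beta\ge\sqrt L$, this gives the crude bound
$$
\theta_t\le C(\beta/\sqrt L)^t \tag{24}
$$
for bounded $t$. Splitting the expectation at $\|S\|_\infty=C\sqrt L$, with $C$ large, also gives
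$$
H(l,0,\nu)\le CL^{\nu/2}H(l,0,0)+C. \tag{25}
$$

*Step 1: two algebraic identities.* Let $J\in\mathcal J_l$ with $l\le t^*$, and fix $k_0\in J$. Let $V$ be the $p\times l$ matrix with columns $v_k-v_{k_0}$, $k\in J\setminus\{k_0\}$. Put
$$
G_J=\det(V^T\Sigma V),\qquad\Gamma_J=V(V^T\Sigma V)^{-1}V^T,\qquad P_J=\Gamma_J\Sigma.
$$
For $l=0$ these are $1$, $0$ and $0$.

The matrix $V$ has integer entries, independent columns, and at most $l+1$ nonzero rows. So (7) gives $\kappa^l\le G_J\le C$, and Cramer's rule gives $\|\Gamma_J\|_1\le C$. The map $P_J$ is the orthogonal projection onto the column space of $V$ for the form $(u,u')=u^T\Sigma u'$. Define
$$
o_J=(I-P_J)v_{k_0},\qquad z_{J,k}=(I-P_J)(v_k-v_{k_0}).
$$
None of $G_J,P_J,o_J,z_{J,k}$ depends on the choice of $k_0$. The last two have $\ell_1$ norm at most $C$. Moreover, $z_{J,k}=0$ unless $J\cup\{k\}\in\mathcal J_{l+1}$.

Apply $I-P_J$ to $\nabla f_J=\beta f_J\sum_{j\in J}(v_j-\bar v)$. This gives the first identity,
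$$
\nabla f_J=\Gamma_J\Sigma\nabla f_J-(l+1)\sum_kz_{J,k}\,f_{J\cup\{k\}}. \tag{26}
$$

Now let $l<t^*$ and $J'=J\cup\{k\}\in\mathcal J_{l+1}$. The point $o_{J'}$ lies in the affine hull of the $v_j$, $j\in J'$. Write $o_{J'}=\sum_{j\in J'}\lambda_jv_j$ with $\sum_j\lambda_j=1$, and let $z=z_{J,k}$. Then $(I-P_J)o_{J'}=o_J+\lambda_kz$.

The vector $z$ is orthogonal to the range of $P_J$ and to $o_{J'}$. Hence $(o_J,z)=-\lambda_k(z,z)$. Also $G_{J'}=G_J(z,z)$. Therefore $-G_J(o_J,z_{J,k})=\lambda_kG_{J'}$.

Pair (26) with $G_Jo_J$ in the form $(\cdot,\cdot)$. The first term on the right drops out, since $o_J$ is orthogonal to the range of $P_J$. Sum over $J$, and use $\sum_{k\in J'}\lambda_k=1$ for each $J'$. This gives the second identity,
$$
\sum_{J\in\mathcal J_l}G_J\,(\Sigma o_J)\cdot\nabla f_J=(l+1)\sum_{J'\in\mathcal J_{l+1}}G_{J'}f_{J'}. \tag{27}
$$
It is a discrete relative of the divergence formula for elementary symmetric functions of a Hessian (Reilly, 1973).

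*Step 2: integration by parts.* We use the cumulant expansion of Barbour (1986) and Khorunzhy, Khoruzhenko and Pastur (1996). Let $\chi^{(r)}$ be the $r$-th cumulant tensor of $S$, so that $\|\chi^{(r)}\|_{\max}\le Cn^{1-r/2}$. Let $s=\lceil t^*/\delta\rceil$. For smooth $\phi$ and $\|y\|_1\le C$,
$$
\mathbb E(y\cdot S)\phi(S)=\mathbb E(\Sigma y)\cdot\nabla\phi(S)+\sum_{r=2}^s\frac{\langle\chi^{(r+1)},\,y\otimes\mathbb E\nabla^r\phi(S)\rangle}{r!}+\mathrm{Rem}, \tag{28}
$$
where
$$
|\mathrm{Rem}|\le Cn^{-s/2}\,\mathbb E\sup_{\|u\|_\infty\le2B/\sqrt n}\|\nabla^{s+1}\phi(S+u)\|_1.
$$

To verify this, consider one summand $\xi_i$ and condition on the others. The corresponding identity has no remainder for polynomials of degree at most $s$, by the relation $\nabla\Psi=\Psi\,\nabla\log\Psi$ for the moment generating function $\Psi$ of $\xi_i$. Subtracting from $\phi$ its Taylor polynomial at $S-\xi_i$ leaves an error at most $Cn^{-(s+2)/2}$ times the expected supremum above. Summing over $i$ gives (28).

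Let $t=l+a+\nu+1\le t^*$ and $\varepsilon=\sqrt{L/n}\le1$, and define
$$
\mathcal E_t=1+\sum_{r=1}^s\varepsilon^r\theta_{t+r}.
$$
For each $J\in\mathcal J_l$, choose a monomial $Q_J$ of degree $\nu$ and a vector $y_J$ with $\|y_J\|_1\le C$. Apply (28) with $y=y_J$ to every entry of $Q_J\nabla^af_J$, and sum the absolute values over the entries and over $J$. The contributions are as follows.

- The left-hand sides total at most $CH(l,a,\nu+1)$.
- The terms in which $(\Sigma y_J)\cdot\nabla$ acts on $Q_J$ total at most $CH(l,a,\nu-1)$.
- By the product rule, the terms of order $r\ge2$ total at most
$$
Cn^{-(r-1)/2}L^{(t+r-1)/2}\theta_{t+r-1}=CL^{t/2}\varepsilon^{r-1}\theta_{t+r-1}.
$$
- By (23), the remainders total at most $Cn^{-s/2}\beta^{l+a+s+1}L^{\nu/2}\le Cn^{-s\delta}\beta^t\le C$.

Consequently,
$$
\sum_{J\in\mathcal J_l}\big\|\mathbb E\,Q_J\,(\Sigma y_J\cdot\nabla)\nabla^af_J\big\|_1\le C\{H(l,a,\nu+1)+H(l,a,\nu-1)+L^{t/2}\mathcal E_t\}. \tag{29}
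$$

*Step 3: recursion.* Fix $t\le t^*$. We show $\theta_t\le C\mathcal E_t$, using that $\mathcal E_t$ is nondecreasing in $t$.

First consider $a=0$. For $l<t$, identity (27), the bounds on $G_J$, and (29) with $y_J=G_Jo_J$ give
$$
H(l+1,0,0)\le C\{H(l,0,1)+L^{(l+1)/2}\mathcal E_t\}.
$$
Start from $H(0,0,0)=1$ and alternate this inequality with (25). We obtain $H(l,0,\nu)\le CL^{(l+\nu)/2}\mathcal E_t$ for $l+\nu\le t$.

Next, the first term on the right of (26) equals $\sum_je_j(\Sigma y_{J,j})\cdot\nabla f_J$, where $y_{J,j}$ is the $j$-th row of $\Gamma_J$. At most $l+1$ of these rows are nonzero. In the second term, each set of $\mathcal J_{l+1}$ arises from at most $l+2$ pairs $(J,k)$. Differentiate (26) $a$ times, multiply by $Q_J$, and use (29). For $l+a+\nu+1\le t$ this yields
$$
H(l,a+1,\nu)\le C\{H(l+1,a,\nu)+H(l,a,\nu+1)+H(l,a,\nu-1)+L^{(l+a+\nu+1)/2}\mathcal E_t\}.
$$
Induction on $a$ now gives
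$$
\theta_t\le C\Big(1+\sum_{r=1}^s\varepsilon^r\theta_{t+r}\Big),\qquad t\le t^*. \tag{30}
$$

Finally, $\varepsilon\beta/\sqrt L=n^{-\delta}\le1$. Use (24) for indices above $t^*$ and apply downward induction in (30). The result is
$$
\theta_t\le C\{1+\varepsilon^{t^*+1-t}(\beta/\sqrt L)^{t^*+1}\}\le C\{1+n^{-\delta(t^*+1-t)}n^{t/2}\}.
$$
By the choice of $t^*$, this is bounded for $t=a^*$. ∎

### A4. Proofs of the results in Section 5

**A4.1. Proof of Proposition 1.** The function $|x|$ is not a polynomial on $[-1,1]$. By the Hahn–Banach and Riesz theorems, some signed measure on $[-1,1]$ annihilates all polynomials of degree at most $m$ but not $|x|$. Normalize its positive and negative parts, and multiply each resulting random variable by an independent fair sign. This gives centered variables $\zeta,\zeta'\in[-1,1]$ with the same first $m$ moments and $\gamma_m=|\mathbb E|\zeta|-\mathbb E|\zeta'||>0$.

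Index the coordinates by $(j,k)\in\{1,\dots,p_1\}\times\{\pm1\}^\ell$. Put $s^2=\ell\lambda^2\mathbb E\zeta^2$, which we may assume is at most $1/4$, and
$$
S_{n,(j,k)}=\sqrt{1-s^2}\,Y_j+\lambda\sum_{i=1}^\ell k_i\zeta_i.
$$
Here the $Y_j$ are independent standard normal variables and the $\zeta_i$ are independent copies of $\zeta$. Define $S_n'$ in the same way with $\zeta'$.

Split the Gaussian vector into $n-\ell$ i.i.d. summands. Since $q>2$, their contribution to $\mathfrak M_q^qn^{1-q/2}$ vanishes as $n\to\infty$. For large $n$ this gives the bound on $\mathfrak M_q$. Coordinates with different $j$ have absolute correlation at most $s^2$, so $N(1)\le2^\ell$ and $K\le2\ell$. The bound on $g$ follows from $\ell\lambda\le1$.

Now $T_n=\sqrt{1-s^2}\max_jY_j+\lambda\sum_i|\zeta_i|$. The distribution function $F(t)=\Phi(t/\sqrt{1-s^2})^{p_1}$ of the first term satisfies $\sup F'\ge\sqrt{\log p_1}/C_0$ and $\sup|F''|\le C_0\log p_1$, by the usual bounds on Mills' ratio. Taylor expansion at a maximizer of $F'$ gives
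$$
\rho_n\ge\gamma_m\ell\lambda\sqrt{\log p_1}/C_0-C_0(\ell\lambda)^2\log p_1.
$$
The second term is at most half of the first when $C_m$ is large. ∎

**A4.2. Proof of Proposition 2.** Let $\psi$ be the cumulant generating function of $\mu$ and $I$ its Legendre transform. Cramér's theorem (Petrov, 1975, Chapter VIII) states that for $1\le x=o(\sqrt n)$,
$$
\mathbb P\{S_{n,1}>x\}=\{1-\Phi(x)\}\,e^{x^2/2-nI(x/\sqrt n)}\{1+O(x/\sqrt n)\}. \tag{31}
$$
The same holds for $\mu'$. In (i) and (ii) below, $x\sim\sqrt{2\log p}$.

(i) The two cumulant generating functions differ by $\gamma y^{m+1}+O(y^{m+2})$ near zero, with $\gamma\ne0$. Their Legendre transforms therefore differ by $-\gamma z^{m+1}+O(z^{m+2})$.

Choose $x$ with $p\,\mathbb P\{S_{n,1}'>x\}=1$. By (31), $p\,\mathbb P\{S_{n,1}>x\}=e^u$ with $|u|\ge\Delta_n/C-C\sqrt{(\log p)/n}$. The probabilities $\mathbb P\{T_n'\le x\}=(1-1/p)^p$ and $\mathbb P\{T_n\le x\}=(1-e^u/p)^p$ differ by at least $\min(1,|u|)/C$.

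(ii) By (31) we can choose $x$ with $p\,\mathbb P\{S_{n,1}>x\}\to1$, and then $p\,\mathbb P\{S_{n,1}>x+1/x\}\to1/e$. So $T_n$ falls in $(x,x+1/x]$ with probability bounded away from zero. This interval contains $O(\sqrt n/x)$ possible values of $T_n$, one of which has probability at least $x/(C\sqrt n)$. The law of $T_n'$ has no atoms, and the claim follows.

(iii) Choose $x$ with $p\,\mathbb P\{S_{n,1}>x\}=\log n$. Then $x\sim\sqrt{2\log p}$ and $\mathbb P\{T_n\le x\}\le1/n$. Let $y=I'(x/\sqrt n)\sim x/\sqrt n$. The assumptions on the odd moments give $\psi(y)-\psi(-y)\ge y^{m+1}/C$.

With probability tending to one, at least $n/3$ of the signs $W_i$ are negative. Given such signs, the union and Chernoff bounds, followed by (31), give
$$
\mathbb P\{T_n^*>x\mid W\}\le p\exp\{-nI(x/\sqrt n)-ny^{m+1}/C\}\le Cx(\log n)\,e^{-\Delta_n/C}.
$$
This tends to zero because $\Delta_n\ge n^{\epsilon}$. Hence $\mathbb P\{T_n^*\ge T_n\}\to0$. So $\hat\alpha\to0$ in probability, and the test rejects with probability tending to one. ∎
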